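\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{{\rm i}}
\newcommand{\E}{\mathcal E}
\newcommand{\EA}{\mathscr E_A}
\newcommand{\W}{\mathcal W_A}
\newcommand{\Sc}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ent}{Ent}

\title{Sharp Sobolev inequalities for magnetic commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the best constant in the quantum Sobolev inequality, which bounds a Schatten norm of an operator by its commutators with position and magnetic momentum. For every continuous magnetic potential it is the Aubin--Talenti constant of the phase space, and it is never attained. The proof derives the sharp Sobolev inequality from a sharp logarithmic one, and works on Riemannian manifolds too.
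\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

Since the work of Aubin and Talenti \cite{Au,Ta}, the sharp inequality
\begin{equation}\label{AT}
\int_{\R^d}|\nabla a|^2dz\geq S_d\|a\|_{L^{2d/(d-2)}}^2,\qquad
S_d=\pi d(d-2)\Big(\frac{\Gamma(d/2)}{\Gamma(d)}\Big)^{2/d},\quad d\geq3,
\end{equation}
has been a basic tool in critical variational problems. In quantum mechanics, a function $a$ on the phase space $\R^{2n}$ is replaced by an operator on $L^2(\R^n)$, through Weyl's {\em mid-point rule}
$$
\Op(a)\psi(x)=\frac1{(2\pi)^n}\int_{\R^{2n}}e^{\iu(x-y)\cdot\xi}\,a\Big(\frac{x+y}2,\xi\Big)\psi(y)\,dyd\xi .
$$
The integral becomes the trace $\tau=(2\pi)^n\tr$, and Lebesgue norms become the Schatten norms $\|X\|_s=(\tau|X|^s)^{1/s}$. Derivatives become commutators with position and momentum. In the presence of a {\em magnetic potential} $A:\R^n\to\R^n$ these observables are
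$$
Z_j=x_j,\qquad Z_{n+j}=-\iu\partial_j-A_j(x),\qquad j=1,\dots,n.
$$
The counterpart of \eqref{AT} is the {\em quantum Sobolev inequality}
\begin{equation}\label{QS}
\sum_{k=1}^{2n}\|[Z_k,X]\|_2^2\geq c\,\|X\|_{2n/(n-1)}^2,\qquad n\geq2.
\end{equation}
For $A=0$ and $X=\Op(a)$ its left-hand side equals $\|\nabla a\|_{L^2}^2$, and \eqref{QS} is the Sobolev embedding of noncommutative Euclidean space, see \cite{Mc}. If $X$ is the square root of a density matrix, it is an uncertainty principle for the Wigner--Yanase skew information \cite{WY}.

For $A=0$, Lafleche \cite{La} proved \eqref{QS} with explicit estimates on the best constant, but did not determine it. When $n=2$ the exponent is $4$, and the value follows by dominating a twisted convolution by an ordinary one, as in \cite{KR}. When $n\geq3$ the exponent lies in $(2,3]$ and, as far as we know, the best constant has remained unknown even without a field. Recently Qiu and Xiong \cite{QX} proved the sharp Hausdorff--Young inequality for the Weyl transform. For $A=0$ it yields the sharp {\em logarithmic} Sobolev inequality, whose extremal profiles are Gaussians. Here we settle the critical inequality \eqref{QS}, in all dimensions and with a magnetic field.

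\vskip4pt
From now on $A$ is an arbitrary continuous potential. We work with the energy
$$
\EA(X)=2n\prod_{k=1}^{2n}\|[Z_k,X]\|_2^{1/n},
$$
which does not exceed the left-hand side of \eqref{QS}. It is defined on the space $\W$ of compact operators with Hilbert--Schmidt commutators, see Section~\ref{setting}. Consider the problem
\begin{equation}\tag{$\mathscr M_A^c$}
\mathscr M_A^c=\inf\big\{\EA(X):X\in\W,\ \|X\|_{2n/(n-1)}=1\big\}.
\end{equation}
The main result of the paper is the following.

\begin{theorem}[Critical case]\label{main}
Let $n\geq2$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\mathscr M_A^c=S_{2n}$, and \eqref{QS} holds on $\W$ with $c=S_{2n}$. For $A=0$ this is the best constant in \eqref{QS};
\item the infimum $\mathscr M_A^c$ is not attained.
\end{enumerate}
\end{theorem}

\noindent
In particular, $S_{2n}\|\Op(a)\|_{2n/(n-1)}^2\leq\|\nabla a\|_{L^2}^2$ for every Schwartz symbol $a$.

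We treat a family of subcritical problems as well. For real numbers $\beta\geq d\geq2$ with $\beta>2$, put
\begin{equation}\label{Cb}
r=\frac\beta{\beta-2},\qquad\gamma=\beta-1-\frac d2,\qquad
C_\beta=\frac{\Gamma(\gamma+1)}{\Gamma(\beta)}\Big(\frac{\pi d(\beta-2)^2}{2\gamma}\Big)^{d/2}\Big(\frac{\beta-1}\gamma\Big)^{\beta-d}.
\end{equation}
These are the sharp Gagliardo--Nirenberg constants of $\R^d$ found by Del Pino and Dolbeault \cite{DD}, and $C_d=S_d^{d/2}$. With $d=2n$, let
\begin{equation}\tag{$\mathscr M_{A,\beta}$}
\mathscr M_{A,\beta}=\inf\big\{\EA(X)^n\,\|X\|_{r+1}^{(r+1)(\beta-2n)}:X\in\W,\ \|X\|_{2r}=1\big\}.
\end{equation}

\begin{theorem}[Subcritical case]\label{main2}
Let $n\geq1$ and $\beta>2n$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\mathscr M_{A,\beta}=C_\beta$;
\item the infimum $\mathscr M_{A,\beta}$ is not attained.
\end{enumerate}
\end{theorem}

Our treatment of the magnetic potential follows d'Avenia and Squassina \cite[Section 4.3]{DS}, see also \cite{BB}. They write a fractional magnetic energy as an integral over pairs of points and show that its critical Sobolev constant does not depend on $A$. A two-point diamagnetic inequality gives the lower bound. A concentrating dilation, which erases the field, gives the upper bound. The strictness of the two-point inequality is an obstruction to minimizers.

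For operators the dilation still works, but the lower bound does not carry over. A Schatten norm of a kernel $K$ is dominated by that of $|K|$, in general, only for even exponents. Symmetrization is of no help either: a function with the distribution of a compact operator is a step function, of infinite energy. We proceed in two steps.

First we use the invariance under the gauge factors $e^{\iu\eta\cdot x}$, also a tool of \cite{DS}, with $\eta$ continued to complex values. This bounds the entropy of an operator in terms of $|K|$ alone. The diamagnetic inequality then gives the sharp logarithmic Sobolev inequality for every $A$. This step adapts the heat flow of Janson \cite{Ja}. A flow combined with a Hessian inequality for the trace is also the method of \cite{QX}.

Next we write the energy as a sum of Gagliardo type over pairs of eigenvectors. A two-point inequality shows that the sharp inequality with parameter $\beta+1$ implies the one with parameter $\beta$. The logarithmic inequality is the case $\beta=\infty$, so we can descend from it to $\beta=d$. The comparison of consecutive constants, by testing with a power of a minimizer, is due to Case \cite{Ca} for weighted Yamabe constants of compact manifolds. A related implication was found by Carlen, Carrillo and Loss \cite{CCL}. Our argument does not cover fractional derivatives, nor commutator norms other than $\|\cdot\|_2$.

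Logarithmic and ordinary Sobolev inequalities are known to be equivalent up to constants \cite{BCLS}. The second step shows that nothing is lost in the constant, and we record its Riemannian version.

\begin{theorem}[Riemannian case]\label{main3}
Let $\Sigma$ be a Riemannian manifold of dimension $m\geq3$ without boundary, $V\in C(\Sigma)$ and $\kappa>0$. Assume that
\begin{equation}\label{LSV}
\int_\Sigma(|\nabla u|^2+Vu^2)\geq\kappa\,\frac{\pi em}2\exp\Big(\frac2m\int_\Sigma u^2\log u^2\Big)
\end{equation}
for all $u\in C_c^\infty(\Sigma)$ with $\|u\|_{L^2}=1$. Then
$$
\int_\Sigma\Big(|\nabla u|^2+\frac{m-2}{m-1}Vu^2\Big)\geq\kappa S_m\|u\|_{L^{2m/(m-2)}}^2\quad\text{for all $u\in C_c^\infty(\Sigma)$.}
$$
\end{theorem}

\noindent
As a by-product, the sharp inequality \eqref{AT} holds on minimal submanifolds of any codimension (Corollary~\ref{geom}). In codimension at most two this follows from Brendle's isoperimetric inequality \cite{Br1}.

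Section~\ref{setting} describes the space $\W$ and the two-point form of the energy. Section~\ref{prelim} contains the logarithmic inequality and the lemmas behind the descent. The theorems are proved in Section~\ref{proofs}.

\vskip8pt
\noindent
{\bf Notations.} An integral operator is identified with its kernel. We write $\|K\|_{\Sc^s}=(\tr|K|^s)^{1/s}$ for Schatten norms taken with the usual trace, and $\|u\|_{L^s}$ for norms of functions. The operator $\psi\mapsto\langle e,\psi\rangle e$ is denoted by $|e\rangle\langle e|$. For $\|u\|_{L^2}=1$ we set $\Ent(u)=\int u^2\log u^2$. If $\E(\cdot,\cdot)$ is a symmetric bilinear form, then $\E(u)=\E(u,u)$.

\section{Functional setting}\label{setting}

If $\varphi$ is a primitive of $A_j$ in the variable $x_j$, then $Z_{n+j}=e^{\iu\varphi}(-\iu\partial_j)e^{-\iu\varphi}$. Hence each $Z_k$ is self-adjoint on its maximal domain $D(Z_k)$ and has no eigenvectors. We put $U_k(t)=e^{\iu tZ_k}$ and $\mathcal D=\bigcap_kD(Z_k)$. Since $A$ is locally bounded, cutting off and mollifying shows that $C_c^\infty(\R^n)$ is dense in $\mathcal D$ for the sum of the graph norms.

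\begin{definition}\rm
$\W$ is the space of compact operators $X$ such that, for every $k$, $X$ maps $D(Z_k)$ into itself and $[Z_k,X]$ extends to a Hilbert--Schmidt operator.
\end{definition}

\begin{lemma}[Difference quotients]\label{dq}
A compact operator $X$ belongs to $\W$ if and only if $\sup_{t\neq0}|t|^{-1}\|[U_k(t),X]\|_2<\infty$ for all $k$. In that case the supremum equals $\|[Z_k,X]\|_2$, and $(\iu t)^{-1}[U_k(t),X]\to[Z_k,X]$ strongly as $t\to0$.
\end{lemma}

\begin{proof}
If $X\in\W$, then $[U_k(t),X]=\iu\int_0^tU_k(s)[Z_k,X]U_k(t-s)\,ds$. This gives the convergence and bounds the supremum by $\|[Z_k,X]\|_2$. Conversely, let the supremum be finite and $\psi\in D(Z_k)$. Then $\|(U_k(t)-1)X\psi\|_{L^2}\leq C|t|$, so $X\psi\in D(Z_k)$ and $(\iu t)^{-1}[U_k(t),X]\psi\to[Z_k,X]\psi$. By Fatou's lemma, $\|[Z_k,X]\|_2$ does not exceed the supremum.
\end{proof}

If $0\neq X\in\W$, none of the commutators $[Z_k,X]$ vanishes. Otherwise $U_k(t)$ would preserve a finite-dimensional eigenspace of $X^*X$, and $Z_k$ would have an eigenvector. Call $\omega\in(0,\infty)^{2n}$ a {\em weight} if $\prod_k\omega_k=1$. The inequality between arithmetic and geometric means gives
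\begin{equation}\label{weights}
\EA(X)=\min_{\omega}\E_\omega(X),\qquad\E_\omega(X):=\sum_{k=1}^{2n}\omega_k\|[Z_k,X]\|_2^2 .
\end{equation}
If $X$ is self-adjoint, with orthonormal eigenbasis $\{e_a\}_{a\in\N}$ and eigenvalues $u_a$, and $U$ is unitary, then
\begin{equation}\label{unit}
\|[U,X]\|_2^2=(2\pi)^n\sum_{a,b}|\langle e_a,Ue_b\rangle|^2(u_a-u_b)^2 .
\end{equation}

\begin{lemma}[Two-point formula]\label{twopoint}
Let $0\leq Y\in\W$ have orthonormal eigenbasis $\{e_a\}$ and eigenvalues $\lambda_a$. Then $f(Y)\in\W$ for every real locally Lipschitz $f$ with $f(0)=0$, and $e_a\in\mathcal D$ whenever $\lambda_a>0$. Moreover, for each weight $\omega$ there are numbers $T_{ab}=T_{ba}\geq0$ such that
\begin{equation}\label{gagl}
\E_\omega(X_u)=\sum_{a,b}T_{ab}(u_a-u_b)^2,\qquad X_u:=\sum_au_a|e_a\rangle\langle e_a|,
\end{equation}
for every real sequence $u$ which vanishes where $\lambda$ does and satisfies $X_u\in\W$.
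\end{lemma}

\begin{proof}
The first claim follows from \eqref{unit} and Lemma~\ref{dq}. In particular, the projection onto the eigenspace of a positive eigenvalue belongs to $\W$. It maps the dense subspace $D(Z_k)$ onto that finite-dimensional eigenspace, which therefore lies in $D(Z_k)$. If $\lambda_b>0$, Lemma~\ref{dq} gives $\langle e_a,[Z_k,X_u]e_b\rangle=(u_b-u_a)\langle e_a,Z_ke_b\rangle$. The case $\lambda_a>0$ is symmetric, and the matrix element vanishes if $\lambda_a=\lambda_b=0$. So we may take $T_{ab}=T_{ba}=(2\pi)^n\sum_k\omega_k|\langle e_a,Z_ke_b\rangle|^2$ when $\lambda_b>0$, and $T_{ab}=0$ when $\lambda_a=\lambda_b=0$.
\end{proof}

Note that $X_u\in\W$ whenever $u$ is supported in a finite subset of $\{\lambda>0\}$.

\begin{lemma}[Diamagnetic inequalities]\label{dia}
\
\begin{enumerate}[label=(\roman*)]
\item If $X$ has a kernel $K\in C_c^\infty(\R^{2n})$ and $k(\zeta,y)=|K(y+\zeta,y)|$, then for $j=1,\dots,n$
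$$
\|[Z_j,X]\|_{\Sc^2}^2=\int_{\R^{2n}}\zeta_j^2k^2\,d\zeta dy,\qquad
\|[Z_{n+j},X]\|_{\Sc^2}^2\geq\int_{\R^{2n}}|\partial_{y_j}k|^2d\zeta dy .
$$
\item If $0\neq X\in\W$, there are a weight $\omega$ and $0\leq Y\in\W$, with the same nonzero singular values as $X$, such that $\E_\omega(Y)\leq\EA(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The two commutators have kernels $(x_j-y_j)K$ and
\begin{equation}\label{kernel}
-\iu(\partial_{x_j}+\partial_{y_j})K-(A_j(x)-A_j(y))K .
\end{equation}
Since $A$ is real, the modulus of \eqref{kernel} is at least $\big|(\partial_{x_j}+\partial_{y_j})|K|\big|$ almost everywhere.

(ii) Apply \eqref{unit} on $L^2\oplus L^2$, with $U=U_k(t)\oplus U_k(t)$, to $\big(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\big)$ and to its modulus $|X^*|\oplus|X|$. Since $\big||u_a|-|u_b|\big|\leq|u_a-u_b|$, we obtain
$$
\|[U_k(t),|X|]\|_2^2+\|[U_k(t),|X^*|]\|_2^2\leq2t^2\|[Z_k,X]\|_2^2 .
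$$
By Lemma~\ref{dq} and Fatou's lemma, $|X|,|X^*|\in\W$ and $\E_\omega(|X|)+\E_\omega(|X^*|)\leq2\E_\omega(X)$. Choose $\omega$ optimal in \eqref{weights}. Then one of $|X|$ and $|X^*|$ can serve as $Y$. This form of the modulus inequality is due to Araki and Yamagami \cite{AY}.
\end{proof}

\section{Preliminary facts}\label{prelim}

We first prove the logarithmic inequality. In the next three lemmas $q>2$ and $p=q/(q-1)$.

\begin{lemma}[Hessian of the trace]\label{hess}
The function $\Phi(F)=q^{-1}\tr|F|^q$ is $C^2$ on the real vector space of complex square matrices of a given size. Its Hessian $Q$ at any point satisfies $Q(\iu G)\leq(q-1)Q(G)$ for all $G$.
\end{lemma}

\begin{proof}
We have $\Phi(F)=(2q)^{-1}\tr\big|\big(\begin{smallmatrix}0&F\\F^*&0\end{smallmatrix}\big)\big|^q$, and $t\mapsto|t|^q$ is $C^2$. By unitary invariance on both sides, assume $F={\rm diag}(s_a)$ with $s_a\geq0$. The block matrix has eigenvalues $\pm s_a$. Write $G=G'+\iu G''$ with $G',G''$ Hermitian. The Daleckii--Krein formula \cite[Theorem V.3.3]{Bh} gives
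$$
Q(G)=\sum_{a,b}\big(\alpha^-_{ab}|G'_{ab}|^2+\alpha^+_{ab}|G''_{ab}|^2\big),\qquad
\alpha^\pm_{ab}=\frac{s_a^{q-1}\pm s_b^{q-1}}{s_a\pm s_b},
$$
with the quotients extended by continuity. If $s_a/s_b=e^{2\theta}$, then
$$
\frac{\alpha^-_{ab}}{\alpha^+_{ab}}=\frac{\tanh((q-1)\theta)}{\tanh\theta}\in[1,q-1].
$$
So $\alpha^+_{ab}\leq\alpha^-_{ab}\leq(q-1)\alpha^+_{ab}$ in all cases. Replacing $G$ by $\iu G$ exchanges $G'$ and $G''$ up to a sign, and the claim follows.
\end{proof}

\begin{lemma}[Gaussian localization]\label{loc}
For $T>0$ let $\phi_T(\xi)=(pT/\pi)^{n/2p}e^{-T|\xi|^2}$. For $K\in C_c^\infty(\R^{2n})$ put $K_\zeta(x,y)=K(x,y)\phi_T(x-y-\zeta)$. Then
\begin{equation}\label{locineq}
\|K\|_{\Sc^q}^p\leq\int_{\R^n}\|K_\zeta\|_{\Sc^q}^p\,d\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Let first $K$ be a nonzero matrix indexed by a finite subset of $\R^n$. For $t\in\R$ and $z\in\C^n$ set
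$$
F(t,z)_{xy}=K(x,y)\,e^{t|x-y|^2+z\cdot(x-y)} .
$$
Then $\partial_tF=\sum_j\partial_{z_j}^2F$. For real $\eta$, the matrix $F(t,z+\iu\eta)$ is the conjugate of $F(t,z)$ by the gauge factor ${\rm diag}(e^{\iu\eta\cdot x})$. Hence $\Phi(F(t,z+\iu\eta))$ does not depend on $\eta$.

Let $h(t,z)=\log\|F(t,z)\|_{\Sc^q}$ for $z\in\R^n$. Fix a point $(t,z)$ and multiply $K$ by a constant so that $\|F\|_{\Sc^q}=1$ there. Let $\ell$ and $Q$ be the differential and the Hessian of $\Phi$ at $F=F(t,z)$. Differentiating the homogeneity and the phase invariance of $\Phi$ gives, for all $G$,
\begin{equation}\label{euler}
\ell(F)=1,\qquad Q(F,G)=(q-1)\ell(G),\qquad Q(\iu F,\iu G)=\ell(G).
\end{equation}
Put $B_j=\partial_{z_j}F$ and $h_j=\partial_{z_j}h=\ell(B_j)$. Then $G_j=B_j-h_jF$ satisfies $\ell(G_j)=0$, and \eqref{euler} gives
$$
Q(B_j)=Q(G_j)+(q-1)h_j^2,\qquad Q(\iu B_j)=Q(\iu G_j)+h_j^2 .
$$
Differentiating the gauge invariance twice in $\eta_j$, we get $\ell(\partial_{z_j}^2F)=Q(\iu B_j)$. By Lemma~\ref{hess},
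$$
\partial_{z_j}^2h=Q(B_j)+\ell(\partial_{z_j}^2F)-qh_j^2=Q(G_j)+Q(\iu G_j)\geq p\,Q(\iu G_j).
$$
Consequently
$$
\partial_th=\sum_j\big(Q(\iu G_j)+h_j^2\big)\leq\frac1p\Delta h+|\nabla h|^2 .
$$
This says that $w=e^{ph}$ satisfies $\partial_tw\leq p^{-1}\Delta w$. On $[-T,0]\times\R^n$ the function $w$ grows at most exponentially. The maximum principle for the heat equation therefore yields
$$
w(0,0)\leq\Big(\frac p{4\pi T}\Big)^{n/2}\int_{\R^n}e^{-p|z|^2/4T}w(-T,z)\,dz .
$$
The substitution $z=2T\zeta$ turns this into \eqref{locineq}.

Now let $K\in C_c^\infty(\R^{2n})$. Denote by $[x]$ the corner of the cube of the grid $\eps\mathbb Z^n$ containing $x$. By the matrix case, \eqref{locineq} holds for the kernels $K([x],[y])$ and $K_\zeta([x],[y])$. As $\eps\to0$ they converge to $K$ and $K_\zeta$ in $\Sc^2$, hence in $\Sc^q$. The norms of the latter kernels are bounded by $Ce^{-c|\zeta|^2}$, so dominated convergence concludes the proof.
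\end{proof}

\begin{lemma}[A bound independent of the phase]\label{HY}
Let $K\in C_c^\infty(\R^{2n})$ and $k(\zeta,y)=|K(y+\zeta,y)|$. Then
$$
\|K\|_{\Sc^q}\leq\Big(\frac{p^{1/p}}{q^{1/q}}\Big)^{n/2}\Big(\int_{\R^n}\|k(\zeta,\cdot)\|_{L^q}^p\,d\zeta\Big)^{1/p}.
$$
\end{lemma}

\begin{proof}
Write $K_\zeta(x,y)=\phi_T(x-y-\zeta)K(y+\zeta,y)+R_\zeta(x,y)$. The first term is the product of a translation, the convolution with $\phi_T$ and a multiplication. We use the Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Si1},
$$
\|g(-\iu\nabla)f(x)\|_{\Sc^q}\leq(2\pi)^{-n/q}\|g\|_{L^q}\|f\|_{L^q},
$$
with $g(\eta)=(pT/\pi)^{n/2p}(\pi/T)^{n/2}e^{-|\eta|^2/4T}$. It bounds the norm of the first term by $(p^{1/p}q^{-1/q})^{n/2}\|k(\zeta,\cdot)\|_{L^q}$.

Let $K(x,y)=0$ unless $|x|,|y|\leq R$, and put $\psi_T(\xi)=(|\xi|+|\xi|^{n+1})\phi_T(\xi)$. Then
$$
|R_\zeta(x,y)|\leq C(1+|\zeta|)^{-n-1}\psi_T(x-y-\zeta)\,1_{\{|y|\leq R\}} .
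$$
For $|\zeta|\leq4R$ this holds because $K$ is Lipschitz. For $|\zeta|>4R$ we have $K(y+\zeta,y)=0$, and $|x-y-\zeta|\geq|\zeta|/2$ on the support of $K$. Estimating the $\Sc^q$ norm by the Hilbert--Schmidt and operator norms, we find for $T\geq1$
$$
\|R_\zeta\|_{\Sc^q}\leq C(1+|\zeta|)^{-n-1}\|\psi_T\|_{L^2}^{2/q}\|\psi_T\|_{L^1}^{1-2/q}\leq C(1+|\zeta|)^{-n-1}T^{-1/2}.
$$
Insert these bounds in \eqref{locineq} and let $T\to\infty$.
\end{proof}

\begin{proposition}[Logarithmic Sobolev inequality]\label{LSI}
Let $X=\sum_au_a|e_a\rangle\langle e_a|$ be a finite sum with $u_a\in\R$, $e_a\in\mathcal D$ and $\|X\|_2=1$. Then
$$
\tau(X^2\log X^2)\leq n\log\frac{\EA(X)}{\pi en}.
$$
\end{proposition}

\begin{proof}
Both sides are continuous in the $e_a$ for the graph norms, so we may assume $e_a\in C_c^\infty(\R^n)$. Let $K=(2\pi)^{n/2}X$, so that $\|K\|_{\Sc^2}=1$. Let $k$ be as above and $\rho(\zeta)=\int k^2dy$.

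The inequality of Lemma~\ref{HY} becomes an equality at $q=2$. Since $K$ has finite rank and $k$ is bounded with compact support, both sides are differentiable there. Comparing the derivatives gives
\begin{equation}\label{entr}
\tr(K^2\log K^2)\leq-n\log\frac e2+\int_{\R^{2n}}k^2\log\frac{k^2}\rho\,d\zeta dy-\int_{\R^n}\rho\log\rho\,d\zeta .
\end{equation}
Put $D_j=\int|\partial_{y_j}k|^2d\zeta dy$ and $V_j=\int\zeta_j^2\rho\,d\zeta$. The Euclidean logarithmic Sobolev inequality \cite[Theorem 8.14]{LL}, rescaled in each variable, reads
$$
\int_{\R^n}k^2\log\frac{k^2}\rho\,dy\leq\sum_{j=1}^n\Big(\frac{t_j}\pi\int_{\R^n}|\partial_{y_j}k|^2dy-\rho\,\big(1+\tfrac12\log t_j\big)\Big),\qquad t_j>0 .
$$
Integrate in $\zeta$ and choose $t_j=\pi/(2D_j)$. The second term on the right of \eqref{entr} is then at most $\frac12\sum_j\log(2D_j/\pi e)$. Gaussians maximize the entropy for given second moments, so the last term is at most $\frac12\sum_j\log(2\pi eV_j)$. Hence
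$$
\tau(X^2\log X^2)=\tr(K^2\log K^2)-n\log2\pi\leq\frac12\sum_{j=1}^n\log\frac{4V_jD_j}{\pi^2e^2}.
$$
By Lemma~\ref{dia}(i), $V_j=\|[Z_j,X]\|_2^2$ and $D_j\leq\|[Z_{n+j},X]\|_2^2$. The assertion follows.
\end{proof}

\noindent
We turn to the descent. Fix $d\geq2$, a measure space $\Omega$ and positive definite quadratic forms $\E_\beta$ on a space $\mathcal F$ of real functions on $\Omega$. With the notation \eqref{Cb}, set
\begin{equation}\label{J}
J_\beta(u)=\E_\beta(u)^{d/2}\Big(\int_\Omega|u|^{r+1}\Big)^{\beta-d}\Big(\int_\Omega|u|^{2r}\Big)^{-\gamma}.
\end{equation}
The middle factor is omitted if $\beta=d$. The functional $J_\beta$ is homogeneous of degree zero.

\begin{lemma}[Descent step]\label{step}
Let $u\geq0$ be bounded and nonzero, with finite integrals in \eqref{J}. Assume that $u$, $u^r$ and $v=u^{(r+1)/2}$ belong to $\mathcal F$, that $t\mapsto J_\beta(u+tu^r)$ has a local minimum at $t=0$, and that
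\begin{equation}\label{SV}
\E_{\beta+1}(v)\leq\frac{(r+1)^2}{4r}\,\E_\beta(u,u^r).
\end{equation}
Then $J_{\beta+1}(v)/C_{\beta+1}\leq J_\beta(u)/C_\beta$, with strict inequality if \eqref{SV} is strict.
\end{lemma}

\begin{proof}
Put $E=\E_\beta(u)$, $E'=\E_{\beta+1}(v)$ and
$$
M=\int u^{r+1},\qquad N=\int u^{2r},\qquad N'=\int u^{3r-1}.
$$
If $\beta=d$, all terms containing $M$ are to be dropped. The two integrals in $J_{\beta+1}(v)$ are exactly $N$ and $N'$. Since $\gamma+1=\frac d2+(\beta-d)$, we have
\begin{equation}\label{ratio}
\frac{J_{\beta+1}(v)}{J_\beta(u)}=\Big(\frac{E'}E\Big)^{d/2}\Big(\frac NM\Big)^{\beta-d}\Big(\frac N{N'}\Big)^{\gamma+1}.
\end{equation}
The derivative of $\log J_\beta(u+tu^r)$ vanishes at $t=0$, that is,
$$
d\,\frac{\E_\beta(u,u^r)}E+(\beta-d)(r+1)\frac NM=2r\gamma\frac{N'}N .
$$
Dividing by $2r$ and using \eqref{SV}, we obtain
$$
\frac d2\Big(\frac{\beta-2}{\beta-1}\Big)^2\frac{E'}E+(\beta-d)\frac{\beta-1}\beta\,\frac NM\leq\gamma\frac{N'}N .
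$$
The inequality between means, with weights $\frac d2$ and $\beta-d$, now gives
$$
\Big[\Big(\frac{\beta-2}{\beta-1}\Big)^2\frac{E'}E\Big]^{d/2}\Big[\frac{\beta-1}\beta\,\frac NM\Big]^{\beta-d}\leq\Big[\frac\gamma{\gamma+1}\,\frac{N'}N\Big]^{\gamma+1}.
$$
Hence \eqref{ratio} is at most
$$
\Big(\frac{\beta-1}{\beta-2}\Big)^d\Big(\frac\beta{\beta-1}\Big)^{\beta-d}\Big(\frac\gamma{\gamma+1}\Big)^{\gamma+1},
$$
and by \eqref{Cb} this number equals $C_{\beta+1}/C_\beta$. A strict inequality in \eqref{SV} is preserved at each stage.
\end{proof}

\begin{lemma}[The limit $\beta\to\infty$]\label{limit}
We have $C_\beta\to C_\infty:=(\pi ed/2)^{d/2}$. If $\Omega$ has finite measure and $s_0>2$, then
$$
(\beta-d)\log\int_\Omega|u|^{r+1}-\gamma\log\int_\Omega|u|^{2r}\to-\Ent(u),
$$
uniformly for $u$ in a bounded subset of $L^{s_0}(\Omega)$ with $\|u\|_{L^2}=1$.
\end{lemma}

\begin{proof}
The first claim follows from $\Gamma(\beta-d/2)/\Gamma(\beta)\sim\beta^{-d/2}$. Let $\Lambda(s)=\log\int|u|^s$, so that $\Lambda(2)=0$ and $\Lambda'(2)=\frac12\Ent(u)$. For $2\leq s\leq1+s_0/2$ we have $\int|u|^s\geq|\Omega|^{1-s/2}$, and $\int|u|^s(1+\log^2|u|)$ is uniformly bounded. So $\Lambda'$ and $\Lambda''$ are uniformly bounded on this interval. With $\delta=r-1=2/(\beta-2)$, Taylor's formula gives
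$$
(\beta-d)\Lambda(2+\delta)-\gamma\Lambda(2+2\delta)=-2\Lambda'(2)+O(1/\beta).\qedhere
$$
\end{proof}

\section{Best constants and nonexistence of minimizers}\label{proofs}

In the first three subsections $d=2n$, $\beta\geq d$ and $\beta>2$. Theorems~\ref{main} and~\ref{main2} are proved together, since $(\mathscr M_A^c)^n=\mathscr M_{A,2n}$ and $C_{2n}=S_{2n}^n$.

\subsection{The lower bound}

Given $0\neq X\in\W$, take $\omega$ and $Y$ from Lemma~\ref{dia}(ii), and $\lambda_a,e_a,T_{ab}$ from Lemma~\ref{twopoint}. Let $\Omega=\N$, each point having mass $(2\pi)^n$, so that $\int_\Omega|u|^s=\|X_u\|_s^s$. For all $\beta$, let $\E_\beta=\E$ be the double sum in \eqref{gagl}. Then
\begin{equation}\label{start}
\E(\lambda)\leq\EA(X).
\end{equation}
For $\sigma_1>\sigma_2\geq0$, the Cauchy--Schwarz inequality gives the two-point inequality of Stroock and Varopoulos (see \cite{Va})
\begin{equation}\label{two}
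\Big(\sigma_1^{\frac{r+1}2}-\sigma_2^{\frac{r+1}2}\Big)^2=\frac{(r+1)^2}4\Big(\int_{\sigma_2}^{\sigma_1}t^{\frac{r-1}2}dt\Big)^2<\frac{(r+1)^2}{4r}(\sigma_1-\sigma_2)(\sigma_1^r-\sigma_2^r).
\end{equation}
Thus every bounded $u\geq0$ with $0<\E(u)<\infty$ satisfies \eqref{SV}, with strict inequality.

\begin{theorem}[Sharp inequalities]\label{lower}
For every nonzero $X\in\W$,
\begin{equation}\label{GN}
\EA(X)^n\,\|X\|_{r+1}^{(r+1)(\beta-2n)}\geq C_\beta\|X\|_{2r}^{2r\gamma},
\end{equation}
the second factor being omitted if $\beta=2n$.
\end{theorem}

\begin{proof}
Fix $0<\eps<\max_a\lambda_a$. Let $\mathcal F$ be the finite-dimensional space of real sequences supported in $\{a:\lambda_a>\eps\}$. By Lemma~\ref{twopoint} and \eqref{weights}, $\E$ is positive definite on $\mathcal F$. By Proposition~\ref{LSI},
\begin{equation}\label{Jinf}
\E(u)^{d/2}e^{-\Ent(u)}\geq C_\infty\quad\text{for $u\in\mathcal F$ with $\|u\|_{L^2}=1$.}
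\end{equation}
The minimum
$$
\mu_\beta=\min\big\{J_\beta(u)/C_\beta:u\in\mathcal F,\ \|u\|_{L^2}=1\big\}
$$
exists by compactness. It is attained at some $u\geq0$, because $\E(|u|)\leq\E(u)$. Lemma~\ref{step} and \eqref{two} give $\mu_{\beta+1}\leq\mu_\beta$, and this holds for every admissible $\beta$. By Lemma~\ref{limit} and \eqref{Jinf}, $\liminf_j\mu_{\beta+j}\geq1$. Therefore $\mu_\beta\geq1$.

Apply this to $u=(\lambda-\eps)_+$. We have $\E(u)\leq\E(\lambda)\leq\EA(X)$ by \eqref{start}. Letting $\eps\to0$, we obtain \eqref{GN} by monotone convergence.
\end{proof}

\subsection{The upper bound}

The next result completes the proof of part (i) of Theorems~\ref{main} and~\ref{main2}. Its second half is the dilation argument of \cite{DS}.

\begin{theorem}[Optimality]
The constant $C_\beta$ in \eqref{GN} cannot be increased. If $A=0$, this remains true when $\EA(X)$ is replaced by $\sum_k\|[Z_k,X]\|_2^2$.
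\end{theorem}

\begin{proof}
Let $J$ be the functional \eqref{J} on $\R^d$, with the form $\int|\nabla a|^2$. It is invariant under dilations. For $a_0(z)=(1+|z|^2)^{-(\beta-2)/2}$ one computes
$$
N:=\int a_0^{2r}=\pi^{d/2}\frac{\Gamma(\gamma+1)}{\Gamma(\beta)},\qquad
\int a_0^{r+1}=\frac{\beta-1}\gamma N,\qquad
\int|\nabla a_0|^2=\frac{d(\beta-2)^2}{2\gamma}N .
$$
So $J(a_0)=C_\beta$. Cutting off, we find $0\leq a\in C_c^\infty(\R^d)$ with $J(a)$ arbitrarily close to $C_\beta$.

Let first $A=0$. Fix $g\in C_c^\infty(\R^n)$ with $\|g\|_{L^2}=1$. For $z=(y,\eta)$ and real $b\in C_c^\infty(\R^{2n})$ put
$$
g_z(x)=e^{\iu\eta\cdot x}g(x-y),\qquad P_b=\frac1{(2\pi)^n}\int_{\R^{2n}}b(z)|g_z\rangle\langle g_z|\,dz .
$$
The kernel of $P_b$ is smooth with compact support. The function $h(z)=(2\pi)^{-n}|\langle g,g_z\rangle|^2$ is a probability density, and the Berezin--Lieb inequalities (see \cite{Si2}) state that
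$$
\|b*h\|_{L^s}\leq\|P_b\|_s\leq\|b\|_{L^s},\qquad s\geq1 .
$$
Conjugating $P_b$ by $U_k(t)$ translates $b$ along a coordinate axis, a different one for each $k$. Hence $\sum_k\|[Z_k,P_b]\|_2^2\leq\|\nabla b\|_{L^2}^2$ by Lemma~\ref{dq}. Take $b=a(\cdot/L)$. As $L\to\infty$, we have $\|b*h\|_{L^s}/\|b\|_{L^s}\to1$. Thus, for $X=P_b$,
$$
\limsup_{L\to\infty}\Big(\sum_k\|[Z_k,X]\|_2^2\Big)^n\|X\|_{r+1}^{(r+1)(\beta-2n)}\|X\|_{2r}^{-2r\gamma}\leq J(a).
$$
This proves both claims for $A=0$.

For general $A$, let $K$ be the kernel of $X=P_b$ and let $X_\sigma$ have kernel $\sigma^{-n}K(x/\sigma,y/\sigma)$. It is unitarily equivalent to $X$, and $\|[Z_j,X_\sigma]\|_2=\sigma\|[Z_j,X]\|_2$. By \eqref{kernel}, $\sigma\|[Z_{n+j},X_\sigma]\|_2$ is the norm of the operator with kernel
$$
-\iu(\partial_{x_j}+\partial_{y_j})K-\sigma\big(A_j(\sigma x)-A_j(\sigma y)\big)K .
$$
The last term tends to zero in $L^2(\R^{2n})$ as $\sigma\to0$. Hence $\EA(X_\sigma)\to\mathscr E_0(X)$, and the proof is finished.
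\end{proof}

\subsection{Nonexistence}

We can now prove part (ii) of Theorems~\ref{main} and~\ref{main2}.

\begin{theorem}[Nonexistence of minimizers]
If $0\neq X\in\W$ and $\|X\|_{2r}<\infty$, then \eqref{GN} is strict.
\end{theorem}

\begin{proof}
Suppose that equality holds, and keep the notation introduced before Theorem~\ref{lower}. By \eqref{start}, $J_\beta(\lambda)\leq C_\beta$. By Lemma~\ref{twopoint}, the operators $Y+tY^r$ and $Y^{(r+1)/2}$ belong to $\W$. Theorem~\ref{lower} and \eqref{weights} then give
$$
J_\beta(\lambda+t\lambda^r)\geq C_\beta\quad\text{for small $|t|$},\qquad J_{\beta+1}(\lambda^{(r+1)/2})\geq C_{\beta+1}.
$$
So $t=0$ is a local minimum, with value $C_\beta$. Since $\E(\lambda)>0$, inequality \eqref{SV} is strict for $u=\lambda$. Lemma~\ref{step} yields $J_{\beta+1}(\lambda^{(r+1)/2})<C_{\beta+1}$, which is impossible.
\end{proof}

\subsection{Riemannian case}

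Here minimizing sequences could concentrate. We prevent this by running the descent with a dimension $d$ slightly larger than $m$.

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $\Omega\subset\Sigma$ be a relatively compact open set with smooth, possibly empty, boundary. On $\mathcal F=H^1_0(\Omega)$ define
$$
\E_\beta(u)=\int_\Omega\Big(|\nabla u|^2+\frac{\beta-2}{\beta-1}Vu^2\Big),\qquad\E_\infty(u)=\int_\Omega(|\nabla u|^2+Vu^2).
$$
Inequality \eqref{LSV} extends to $\mathcal F$ by continuity. Since $\Ent(u)\geq-\log|\Omega|$, it gives $\E_\infty(u)\geq c_0\|u\|_{L^2}^2$ for some $c_0>0$. For $\beta\geq3$ we have $\E_\beta\geq\frac12\E_\infty$, so these forms are uniformly equivalent to the square of the $H^1$ norm.

Fix $d>m$ and let $\beta\geq d$. For $\|u\|_{L^2}=1$ put $M=\int|u|^{r+1}$ and $N=\int|u|^{2r}$. H\"older's inequality gives
$$
M^2\leq N,\qquad N^{\beta-1-m/2}\leq M^{\beta-m}\|u\|_{L^{2m/(m-2)}}^m .
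$$
With the Sobolev embedding of $\mathcal F$, we get
\begin{equation}\label{coerc}
J_\beta(u)\geq\E_\beta(u)^{d/2}\|u\|_{L^{2m/(m-2)}}^{-m}\geq c\,\E_\beta(u)^{(d-m)/2},
\end{equation}
where $c>0$ does not depend on $\beta$. Since $2r<2m/(m-2)$, Rellich's theorem shows that $\mu_\beta=\inf J_\beta/C_\beta$ is attained at some $u_\beta\geq0$ with $\|u_\beta\|_{L^2}=1$. This function solves a semilinear equation with subcritical growth, so it is bounded. The chain rule shows that \eqref{SV} holds with equality. By Lemma~\ref{step}, $\mu_{\beta+1}\leq\mu_\beta$.

By \eqref{coerc}, the sequence $\{u_{d+j}\}_{j\in\N}$ is therefore bounded in $H^1$. Lemma~\ref{limit} and \eqref{LSV} give
$$
\mu_d\geq\liminf_j\frac{\E_\infty(u_{d+j})^{d/2}e^{-\Ent(u_{d+j})}}{C_\infty}\geq\frac{c_0^{(d-m)/2}(\kappa\pi em/2)^{m/2}}{(\pi ed/2)^{d/2}} .
$$
The right-hand side tends to $\kappa^{m/2}$ as $d\searrow m$. By the definition of $\mu_d$, every $u\in C_c^\infty(\Omega)$ satisfies $\E_d(u)\geq\mu_d^{2/d}S_d\|u\|_{L^{2d/(d-2)}}^2$. It remains to let $d\searrow m$.
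\end{proof}

\begin{corollary}[Submanifolds and Yamabe constants]\label{geom}
Let $m\geq3$.
\begin{enumerate}[label=(\roman*)]
\item If $\Sigma$ is an $m$-dimensional submanifold of a Euclidean space, with mean curvature vector $H$, then for all $u\in C_c^\infty(\Sigma)$
$$
\int_\Sigma\Big(|\nabla u|^2+\frac{m-2}{4(m-1)}|H|^2u^2\Big)\geq S_m\|u\|_{L^{2m/(m-2)}}^2 .
$$
\item If $(\Sigma,g)$ is a closed $m$-manifold with finite Perelman entropy $\nu$, its Yamabe constant is at least $e^{2\nu/m}$ times that of the round sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases we claim that, for $t>0$ and $\|u\|_{L^2}=1$,
\begin{equation}\label{per}
\Ent(u)\leq4t\int_\Sigma(|\nabla u|^2+Vu^2)-m-\frac m2\log(4\pi t)-\nu .
\end{equation}
In case (ii), with $4V$ the scalar curvature, $\nu$ is by definition \cite{Pe} the largest constant with this property.

In case (i) take $V=|H|^2/4$ and $\nu=0$. For closed $\Sigma$, positive $u$ and $t=1$, \eqref{per} is Brendle's inequality \cite{Br2}. Dilating $\Sigma$ gives every $t$, and replacing $u^2$ by $u^2+\eps$ removes the positivity assumption. A general $\Sigma$ reduces to a closed one. Indeed, double a compact neighborhood of the support of $u$, and embed the double in a larger Euclidean space without changing the embedding near that support.

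Optimizing \eqref{per} in $t$ gives \eqref{LSV} with $\kappa=e^{2\nu/m}$, and Theorem~\ref{main3} applies.
\end{proof}

\end{document}
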